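\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{que}[equation]{Question}
\newtheorem{hyp}[equation]{Hypotheses}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\gr}{gr}

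\title{Auslander regular Cohen--Macaulay algebras\\ are strongly noetherian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $A$ be a noetherian connected graded algebra over an algebraically closed field $k$. One calls $A$ strongly noetherian if $A\otimes R$ is noetherian for every commutative noetherian $k$-algebra $R$. This is the hypothesis under which graded $A$-modules are known to be parameterised by projective schemes, and under which $A$ maps canonically to a twisted homogeneous coordinate ring. For Artin--Schelter regular algebras it has so far been verified one family at a time.

We prove that $A$ is strongly noetherian whenever it is Auslander regular and Cohen--Macaulay. There is no restriction on the global dimension, on the degrees of the generators or on the characteristic of $k$. The main step is to show that GK dimension is upper semicontinuous in families of graded $A$-modules. We do this by intersecting the base of the family with hypersurfaces that pass through many exceptional fibres, and comparing multiplicities.

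It follows that the point modules, linear modules and fat point modules of such an algebra are governed by projective schemes, and that the canonical map of Rogalski and Zhang exists whenever the algebra is generated in degree 1.
\end{abstract}

\section{Introduction}\label{sec:intro}

\subsection{Overview}\label{subsec:overview}
This paper concerns the relationship between the homological properties of a noncommutative graded algebra and the behaviour of its modules in families. The latter is controlled by a condition due to Artin, Small and Zhang.

\begin{defn}[{\cite[\S 4]{ASZ}}]\label{def:strong}
A $k$-algebra $A$ is \emph{strongly noetherian} if $A\otimes R$ is noetherian for every commutative noetherian $k$-algebra $R$.
\end{defn}

Much of noncommutative projective geometry rests on this condition. Artin and Zhang \cite{AZ} need it to construct Hilbert schemes, and in particular to know that the point scheme of \cite{ATV1} really is a projective scheme. Rogalski and Zhang \cite{RZ1} need it to map an algebra to a twisted homogeneous coordinate ring. The condition cannot be omitted from these results: Rogalski \cite{Ro1} found noetherian connected graded algebras whose point modules are not parameterised by any projective scheme.

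Our starting point is the thesis of Davies \cite{Da} on cocycle twists. Davies shows, by separate arguments, that twisting preserves the strongly noetherian, Auslander regular and Cohen--Macaulay properties \cite[\S 3.2]{Da}. The last two are then used to compute the point scheme of a twisted 4-dimensional Sklyanin algebra, and the first to study a factor ring by means of the canonical map. The same three properties appear side by side throughout the literature on Artin--Schelter regular (AS-regular) algebras, for instance in \cite{LPWZ,ZZ,RZ2}; see \cite{Ro2} for a survey. They are expected to hold for every AS-regular algebra. We are thus led to ask the following.

\begin{que}\label{que:main}
Do the homological properties of a regular algebra force it to be strongly noetherian?
\end{que}

The known proofs of the strongly noetherian property use the particular structure of the algebra. In \cite[\S 4]{ASZ} it is established for twisted homogeneous coordinate rings, and is shown to pass through Ore extensions, filtrations and normal elements. This covers the Sklyanin algebras and the AS-regular algebras of dimension at most 3. Later families have been treated by reducing them to such cases. That method needs a classification, which is incomplete already in dimension 4 (see \cite{In} for recent progress) and out of reach in higher dimensions. The closest results that we know of which use only homological hypotheses are those of Shelton and Vancliff \cite{SV1,SV2}. They describe the point and line modules of a noetherian, Auslander regular, Cohen--Macaulay algebra with Hilbert series $1/(1-t)^4$.

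Our main result answers Question \ref{que:main} in all dimensions. The terms involved are recalled in \S\ref{subsec:homprops}, and the base field is algebraically closed throughout.

\begin{thm}[Theorem \ref{thm:strong}]\label{thm:main}
Let $A$ be a noetherian connected graded algebra that is Auslander regular and Cohen--Macaulay. Then $A$ is strongly noetherian.
\end{thm}

In \cite{ASZ} the strongly noetherian property is used to prove generic flatness. We argue in the opposite direction, and deduce Theorem \ref{thm:main} from the next result.

\begin{thm}[Theorem \ref{thm:flat}]\label{thm:mainflat}
Let $A$ be as in Theorem \ref{thm:main} and let $R$ be a commutative $k$-algebra which is a domain. For every finitely presented graded $A\otimes R$-module $N$ there is a non-zero $h\in R$ such that $N_h$ is flat over $R_h$.
\end{thm}

\subsection{The method}\label{subsec:method}
Each graded component of $N$ is certainly flat away from a proper closed subset of $\Spec R$. The difficulty is that there are infinitely many components, so the union of these subsets could be dense. This is what happens in Rogalski's examples.

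Our first observation is that, for the algebras in Theorem \ref{thm:main}, flatness cannot fail by a small amount. If it fails at a point $s$, then one of the finitely many modules $\Ext^q(N,A\otimes R)$ has a fibre at $s$ whose GK dimension is too large. It is therefore enough to show that the GK dimension of the fibres of a family cannot jump on a dense set.

Our second observation is that such jumps can be counted. Take the base to be $\PP^m$. A dense subset contains about $j^m/m!$ points that are cut out by hypersurfaces of degree $j$. We intersect the family with these hypersurfaces one after another. Every chosen point at which the dimension jumps must split off a component of the largest possible dimension during the first $m-1$ intersections. The multiplicity available for such components is only of order $j^{m-1}$, which gives a contradiction for large $j$.

The procedure of intersecting and then removing the components that lie over a fixed locus is modelled on the algorithm of St\"uckrad and Vogel \cite{StV} in commutative intersection theory. Its commutative justification is Krull's principal ideal theorem. As a substitute we use the double Ext filtration of a module over an Auslander regular ring \cite{Bj,Le}, in the form of Proposition \ref{prop:defect}.

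\subsection{Consequences}\label{subsec:consequences}
Davies points out in \cite[\S 2.1]{Da} that one needs a parameter space for fat point modules before one can hope to use them as point modules are used. In combination with \cite{AZ} and \cite{RZ1}, Theorem \ref{thm:main} supplies such spaces from homological hypotheses alone. The following collects Corollaries \ref{cor:fibres}, \ref{cor:hilb} and \ref{cor:canonical}.

\begin{thm}\label{thm:consequences}
Let $A$ be as in Theorem \ref{thm:main}.
\begin{itemize}
\item[(i)] In a finitely generated family of graded $A$-modules over a noetherian base, only finitely many Hilbert series occur and GK dimension is upper semicontinuous.
\item[(ii)] The graded factor modules of a finitely generated graded module that have a given Hilbert series are parameterised by a projective scheme. This applies to point modules, to linear modules, and to the modules generated in degree 0 with Hilbert series $e/(1-t)$.
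\item[(iii)] If $A$ is generated in degree 1 and has a point module, then there is a homomorphism from $A$ to a twisted homogeneous coordinate ring of its point scheme which is surjective in high degree.
\end{itemize}
\end{thm}

We do not prove that every AS-regular algebra is noetherian, Auslander regular and Cohen--Macaulay. What we show is that the strongly noetherian property is a consequence of these three, and so no longer has to be checked separately.

\subsection{Contents}\label{subsec:contents}
Our conventions are fixed in \S\ref{subsec:conventions}. In \S\ref{sec:background} we reduce our hypotheses to two inequalities on Ext modules, together with a lower bound on multiplicities. The fibres of a family over projective space are studied in \S\ref{sec:fibres}, and \S\ref{sec:semicont} contains the counting argument. Theorems \ref{thm:main} and \ref{thm:mainflat} are proved in \S\ref{sec:strong}. We end with the applications in \S\ref{sec:modules}.

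\subs{}\subsection{Basic conventions and notation}\label{subsec:conventions}
The field $k$ is algebraically closed, of any characteristic, and $\otimes$ means $\otimes_k$. An algebra $A=\bigoplus_{n\in\N}A_n$ is \emph{connected graded} (c.g.) if $A_0=k$ and each $A_n$ is finite-dimensional. We do not assume that it is generated in degree 1. Noetherian means noetherian on both sides, and we abbreviate finitely generated to f.g. When $R$ is a commutative $k$-algebra, $A\otimes R$ is graded by placing $R$ in degree 0, unless we say otherwise.

Results are stated for right modules. Our hypotheses are left-right symmetric, so each result holds for left modules too, and we use this without comment. Graded modules are $\Z$-graded, and $H_M(t)=\sum_n(\dim_kM_n)t^n$ is the Hilbert series of $M$. Degree shifts are suppressed in exact sequences.

\section{Background material}\label{sec:background}
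In this section we recall the properties that appear in Theorem \ref{thm:main} and put them in the form in which they will be used.

\subsection{Homological properties}\label{subsec:homprops}
The \emph{grade} of a f.g.\ module $M$ over a noetherian algebra $A$ is $j(M)=\inf\{q:\Ext^q_A(M,A)\neq 0\}$.

\begin{defn}[{cf.\ \cite{Le}}]\label{def:auslander}
Let $A$ be a noetherian algebra.
\begin{itemize}
\item[(i)] $A$ is \emph{Auslander regular} if it has finite global dimension and $j(N)\geq q$ for every f.g.\ left or right module $M$, every $q$ and every submodule $N$ of $\Ext^q_A(M,A)$.
\item[(ii)] $A$ is \emph{Cohen--Macaulay} if $\GKdim A$ is finite and $j(M)+\GKdim M=\GKdim A$ for every non-zero f.g.\ left or right module $M$.
\end{itemize}
\end{defn}

The following assumptions are in force for the rest of the paper.

\begin{hyp}\label{hyp:main}
$A$ is a noetherian c.g.\ algebra which is Auslander regular and Cohen--Macaulay, and $d=\GKdim A$.
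\end{hyp}

\subsection{Dimension and multiplicity}\label{subsec:mult}
Until the end of \S\ref{sec:background}, let $\Lambda$ denote either $A$ or a polynomial ring over $A$ in finitely many central variables of degree 1, and put $D=\GKdim\Lambda$. Thus $\Lambda$ is a noetherian c.g.\ algebra of finite global dimension.

Every f.g.\ graded $\Lambda$-module $M$ has a finite resolution by f.g.\ graded free modules. Hence $H_M(t)=c_M(t)H_\Lambda(t)$ for some $c_M(t)\in\Z[t^{\pm1}]$, and $H_\Lambda(t)=1/p(t)$ for some $p(t)\in\Z[t]$. If $M\neq0$ then $\GKdim M$ is the order of the pole of $H_M(t)$ at $t=1$ (see \cite[Proposition 2.21]{ATV2} and \cite{SZ}). We write $\dim M$ for this integer, and set $\dim 0=-\infty$. So the statement $\dim M\leq n$, with $n$ negative, means that $M=0$.

Write $p(t)=(1-t)^Dp_1(t)$, and let $\kappa=p_1(1)$. This is a positive integer. For $n\geq0$ and $\dim M\leq n$ we define the \emph{multiplicity}
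\[
e_n(M)=\lim_{t\to1}\,(1-t)^nH_M(t).
\]

\begin{lemma}\label{lem:mult}
Let $M$ be a f.g.\ graded $\Lambda$-module with $\dim M\leq n$, where $n\geq 0$.
\begin{itemize}
\item[(i)] If $M'\subseteq M$ is a graded submodule, then $\dim M=\max\{\dim M',\dim M/M'\}$ and $e_n(M)=e_n(M')+e_n(M/M')$.
\item[(ii)] If $\dim M=n$ then $e_n(M)\geq1/\kappa$. Otherwise $e_n(M)=0$.
\item[(iii)] Suppose that $f$ is a central homogeneous element of degree $j>0$ that acts injectively on $M$, and that $n\geq1$. Then $\dim M/fM=\dim M-1$ and $e_{n-1}(M/fM)=j\,e_n(M)$.
\end{itemize}
\end{lemma}
\begin{proof}
Part (i) holds because Hilbert series are additive and take non-negative values on the interval $(0,1)$. If $\dim M=n$ then $c_M(t)=(1-t)^{D-n}c(t)$ with $c(t)\in\Z[t^{\pm1}]$, and $e_n(M)=c(1)/\kappa$ is positive. This gives (ii). Part (iii) follows from $H_{M/fM}(t)=(1-t^j)H_M(t)$.
\end{proof}

\subsection{Two inequalities}\label{subsec:ineq}
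The Auslander and Cohen--Macaulay conditions enter our arguments only through the next lemma. That these conditions pass to polynomial rings is well known (cf.\ \cite{Le}), but we include the short proof of what we need.

\begin{lemma}\label{lem:ineq}
For every f.g.\ graded $\Lambda$-module $M$ and every $q$:
\begin{itemize}
\item[(i)] $\Ext^q_\Lambda(M,\Lambda)=0$ if $q<D-\dim M$;
\item[(ii)] $\dim\Ext^q_\Lambda(M,\Lambda)\leq D-q$.
\end{itemize}
In particular, $\dim\Ext^q_\Lambda(M,\Lambda)\leq\dim M$.
\end{lemma}
\begin{proof}
The last statement follows from the other two. When $\Lambda=A$, part (i) is contained in the Cohen--Macaulay property. Part (ii) follows on applying that property to $\Ext^q_A(M,A)$, which has grade at least $q$.

Suppose that the result holds for $\Lambda$, and let $M$ be a f.g.\ graded module over $\Lambda'=\Lambda[y]$. Both assertions are preserved by extensions of modules. Since $\Lambda'$ is noetherian, we may therefore assume that $y$ either annihilates $M$ or acts injectively on it. In the first case the assertions follow from the isomorphism $\Ext^q_{\Lambda'}(M,\Lambda')\cong\Ext^{q-1}_\Lambda(M,\Lambda)$.

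In the second case put $E=\Ext^q_{\Lambda'}(M,\Lambda')$. The long exact sequence for multiplication by $y$ on $M$ gives an embedding
\[
E/yE\hookrightarrow\Ext^{q+1}_{\Lambda'}(M/yM,\Lambda')\cong\Ext^q_\Lambda(M/yM,\Lambda).
\]
If $q<D+1-\dim M=D-\dim M/yM$, then the right-hand side vanishes, and $E=0$ by the graded Nakayama lemma. In general $H_E(t)\leq H_{E/yE}(t)/(1-t)$ coefficientwise, and so $\dim E\leq D-q+1$.
\end{proof}

\section{Fibres of a family of modules}\label{sec:fibres}
Here we introduce the dimension of a fibre and examine how it behaves under passing to submodules and duals. The outcome is Proposition \ref{prop:defect}, which controls the submodules of small dimension that appear when a family is intersected with a hypersurface.

Fix $m\geq0$. In this section and the next we write
\[
S=k[y_0,\ldots,y_m],\qquad\Lambda=A\otimes S,\qquad D=d+m+1.
\]
The algebra $\Lambda$ is bigraded by \emph{$A$-degree} and \emph{$y$-degree}. A f.g.\ bigraded $\Lambda$-module should be thought of as a family of graded $A$-modules over $\PP^m$. Its dimension and multiplicity are always taken with respect to total degree, so that \S\ref{sec:background} applies.

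We identify a point $s\in\PP^m$ with its coordinate vector whose first non-zero entry is 1. Let $\fm_s\subset S$ be the maximal ideal of this vector and let $k_s=S/\fm_s$. Let $\fp_s\subset\fm_s$ be the homogeneous prime ideal of $s$, and let $\fn=(y_0,\ldots,y_m)$.

\subsection{Fibre dimension}\label{subsec:fibredim}
The ideal $\fm_s$ is not homogeneous for the $y$-degree, so we begin with modules that carry only the first grading.

\begin{defn}\label{def:fibredim}
Let $M$ be a f.g.\ $\Lambda$-module that is graded by $A$-degree. Its \emph{fibre} at $s$ is the f.g.\ graded $A$-module $M/\fm_sM$, and its \emph{fibre dimension} at $s$ is
\[
\varphi_s(M)=\dim M/\fm_sM.
\]
\end{defn}

\begin{lemma}\label{lem:fibre}
Let $M$ be as in Definition \ref{def:fibredim}.
\begin{itemize}
\item[(i)] If $M'\subseteq M$ is a graded submodule then $\varphi_s(M)=\max\{\varphi_s(M'),\varphi_s(M/M')\}$.
\item[(ii)] If $M$ is annihilated by an element of $S\setminus\fm_s$ then $\varphi_s(M)=-\infty$.
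\item[(iii)] Each $\Tor_i^S(M,k_s)$ is a f.g.\ graded $A$-module of dimension at most $\varphi_s(M)$.
\item[(iv)] If $M$ is bigraded then $\varphi_s(M)\leq\dim M-1$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Taking fibres is right exact, so we need only show that $\varphi_s(M')\leq\varphi_s(M)$. The ideal $\fm_s\Lambda$ is generated by central elements. Its Rees ring is thus a factor of a polynomial ring over $\Lambda$ and is noetherian, so the Artin--Rees lemma holds. Hence $M'\cap\fm_s^rM\subseteq\fm_sM'$ for some $r$, and $M'/\fm_sM'$ is a subquotient of $M/\fm_s^rM$. Each layer $\fm_s^iM/\fm_s^{i+1}M$ of the latter is a factor of a finite direct sum of copies of $M/\fm_sM$. The inequality follows.

(ii) In this case $\fm_sM=M$.

(iii) The Koszul complex exhibits $\Tor_i^S(M,k_s)$ as a subquotient of a finite direct sum of copies of $M$. It is annihilated by $\fm_s$, so it equals its own fibre. Now apply (i).

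(iv) Let $y$ be one of the variables that takes the value 1 at $s$, so that $S/\fp_s=k[y]$ and $\fm_s=\fp_s+(y-1)$. Let $N$ be the factor of $M/\fp_sM$ by its $y$-power torsion submodule. Then $M$ and $N$ have the same fibre $F=N/(y-1)N$. Choose $b$ such that $N$ is generated in $y$-degrees at most $b$. For $b'\geq b$, multiplication by $y$ is a bijection from the part of $N$ of $y$-degree $b'$ to the part of $y$-degree $b'+1$. Each of these parts is therefore isomorphic to $F$ as a graded $A$-module. Consequently $H_M(t)\geq t^bH_F(t)/(1-t)$ coefficientwise, and $\dim M\geq\dim F+1$.
\end{proof}

\subsection{Behaviour under duality}\label{subsec:duality}
By a \emph{complex} we will mean an object $X$ of the bounded derived category of f.g.\ bigraded $\Lambda$-modules. We write
\[
X^\vee=\RHom_\Lambda(X,\Lambda),\qquad X_s=X\Lotimes_Sk_s,\qquad\varphi_s(X)=\max_q\varphi_s(H^q(X)).
\]
Any such $X$ is represented by a bounded complex of f.g.\ bigraded free $\Lambda$-modules, and these are flat over $S$. It follows that
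\begin{equation}\label{eq:basechange}
X^{\vee\vee}\cong X\qquad\text{and}\qquad(X^\vee)_s\cong\RHom_A(X_s,A).
\end{equation}

\begin{lemma}\label{lem:dual}
For every complex $X$ one has
\[
\varphi_s(X)=\max_q\dim H^q(X_s)\qquad\text{and}\qquad\varphi_s(X^\vee)=\varphi_s(X).
\]
\end{lemma}
\begin{proof}
Put $\delta=\max_q\dim H^q(X_s)$. The cohomology of $X_s$ has a finite filtration by subquotients of the modules $\Tor_i^S(H^q(X),k_s)$. Hence $\delta\leq\varphi_s(X)$ by Lemma \ref{lem:fibre}(iii).

For the reverse inequality we use descending induction on $q$. Suppose that $\varphi_s(\tau_{>q}X)\leq\delta$. By what we have just proved, the cohomology of $(\tau_{>q}X)_s$ has dimension at most $\delta$. The truncation triangle shows that the same is true of $(\tau_{\leq q}X)_s$. The $q$'th cohomology of the latter is the fibre of $H^q(X)$, and so $\varphi_s(H^q(X))\leq\delta$. This proves the first equality.

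By \eqref{eq:basechange}, the cohomology of $(X^\vee)_s$ has a finite filtration by subquotients of the modules $\Ext^p_A(H^q(X_s),A)$. These have dimension at most $\delta$ by Lemma \ref{lem:ineq}. Thus $\varphi_s(X^\vee)\leq\varphi_s(X)$, and equality follows by dualising again.
\end{proof}

A module of dimension $D-c$ is Cohen--Macaulay when its only non-zero Ext module is in degree $c$. We measure the failure of this condition near the fibre at $s$ as follows.

\begin{defn}\label{def:defect}
For a f.g.\ bigraded $\Lambda$-module $M$ and an integer $c$, put
\[
\varepsilon_{s,c}(M)=\max_{q>c}\,\varphi_s\big(\Ext^q_\Lambda(M,\Lambda)\big).
\]
\end{defn}

\begin{prop}\label{prop:defect}
Let $M$ be a f.g.\ bigraded $\Lambda$-module and let $T$ be a bigraded submodule.
\begin{itemize}
\item[(i)] If $\dim T<D-c$ then $\varphi_s(T)\leq\varepsilon_{s,c}(M)$.
\item[(ii)] $\varepsilon_{s,c}(M/T)\leq\max\{\varepsilon_{s,c}(M),\varphi_s(T)\}$.
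\item[(iii)] If a homogeneous element $f\in S$ acts injectively on $M$, then $\varepsilon_{s,c+1}(M/fM)\leq\varepsilon_{s,c}(M)$.
\end{itemize}
\end{prop}
\begin{proof}
(i) By Lemma \ref{lem:ineq}(i), the cohomology of $T^\vee$ lies in degrees greater than $c$. The morphism $M^\vee\to T^\vee$ therefore factors through $Y=\tau_{>c}(M^\vee)$. On dualising, we see that the inclusion of $T$ in $M$ factors as $T\to Y^\vee\to M$. Taking cohomology in degree 0 shows that $T$ embeds in $H^0(Y^\vee)$. Lemmas \ref{lem:fibre}(i) and \ref{lem:dual} now give
\[
\varphi_s(T)\leq\varphi_s(Y^\vee)=\varphi_s(Y)=\varepsilon_{s,c}(M).
\]

(ii) Apply Lemma \ref{lem:fibre}(i) to the exact sequence
\[
\Ext^{q-1}_\Lambda(T,\Lambda)\to\Ext^q_\Lambda(M/T,\Lambda)\to\Ext^q_\Lambda(M,\Lambda),
\]
noting that the first term has fibre dimension at most $\varphi_s(T)$ by Lemma \ref{lem:dual}.

(iii) Apply Lemma \ref{lem:fibre}(i), for $q>c+1$, to the exact sequence
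\[
\Ext^{q-1}_\Lambda(M,\Lambda)\to\Ext^q_\Lambda(M/fM,\Lambda)\to\Ext^q_\Lambda(M,\Lambda).\qedhere
\]
\end{proof}

\section{Semicontinuity of GK dimension}\label{sec:semicont}
We keep the notation of \S\ref{sec:fibres}. Our aim in this section is to prove the following result.

\begin{thm}\label{thm:semicont}
Let $M$ be a f.g.\ bigraded $\Lambda$-module and let $\delta$ be an integer such that $\dim M\leq\delta+m+1$. Then $\varphi_s(M)\leq\delta$ for all $s$ in a dense open subset of $\PP^m$.
\end{thm}

Two preliminary lemmas provide the hypersurfaces used in the proof.

\subsection{Choosing hypersurfaces}\label{subsec:hypersurfaces}
For a finite non-empty set $\Sigma\subset\PP^m$ we write $I_\Sigma=\bigcap_{s\in\Sigma}\fp_s$. For a homogeneous ideal $I$ of $S$ and a f.g.\ bigraded $\Lambda$-module $N$, let $\Gamma_I(N)$ be the set of elements of $N$ that are annihilated by a power of $I$. Since $S$ is central, this is a bigraded submodule. It is f.g., so it is annihilated by a single power of $I$, and $\Gamma_I(N/\Gamma_I(N))=0$.

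\begin{lemma}\label{lem:interpolate}
Let $m,j\geq1$, and let $Z\subseteq\PP^m$ be a subset on which no non-zero form of degree $j-1$ vanishes. Then there is a subset $\Sigma\subseteq Z$ with $|\Sigma|=\binom{j+m-1}{m}$ such that $\Sigma$ is the common zero locus of the forms of degree $j$ in $I_\Sigma$.
\end{lemma}
\begin{proof}
The evaluation maps at the points of $Z$ span the dual of $S_{j-1}$. Choose $\Sigma\subseteq Z$ so that they give a basis, and let $\{L_s:s\in\Sigma\}$ be the dual basis of $S_{j-1}$. If $s'\notin\Sigma$, then $L_s(s')\neq0$ for some $s\in\Sigma$. Take a linear form $\ell$ that vanishes at $s$ but not at $s'$. Then $\ell L_s$ has degree $j$ and vanishes on $\Sigma$, but not at $s'$.
\end{proof}

\begin{lemma}\label{lem:regular}
Let $\Sigma$ and $j$ be as in Lemma \ref{lem:interpolate}, and let $N$ be a f.g.\ bigraded $\Lambda$-module with $\Gamma_{I_\Sigma}(N)=0$. Then some form of degree $j$ in $I_\Sigma$ acts injectively on $N$.
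\end{lemma}
\begin{proof}
We first note that $N$ has only finitely many associated primes as an $S$-module. Given any non-zero $\Lambda$-module, choose $\fp$ maximal among the annihilators in $S$ of its non-zero elements. Then $\fp$ is prime, and the elements annihilated by $\fp$ form a non-zero $\Lambda$-submodule that is torsionfree over $S/\fp$. As $N$ is noetherian, it has a finite filtration whose factors are of this form. Every associated prime of $N$ is one of the finitely many primes that occur.

The zero divisors on $N$ are the elements of its associated primes. None of these primes contains $I_\Sigma$, by hypothesis. By the Nullstellensatz, $I_\Sigma$ is the radical of the ideal generated by the vector space $(I_\Sigma)_j$, so none of them contains $(I_\Sigma)_j$ either. Since $k$ is infinite, $(I_\Sigma)_j$ is not a finite union of proper subspaces, and the result follows.
\end{proof}

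\subsection{Counting the exceptional fibres}\label{subsec:count}

\begin{proof}[Proof of Theorem \ref{thm:semicont}]
If $m=0$ then the result is Lemma \ref{lem:fibre}(iv), so we assume that $m\geq1$. We use induction on $\delta$, treating left and right modules together.

Suppose that $\delta<0$, so that $\dim M\leq m$. A bihomogeneous element of $M$ cannot then generate a free $S$-module. Hence each member of a finite bihomogeneous generating set is annihilated by a non-zero form. The product of these forms annihilates $M$, and the result follows from Lemma \ref{lem:fibre}(ii).

Now let $\delta\geq0$, and put
\[
n=\delta+m+1,\qquad c=D-n,\qquad e=e_n(M).
\]
For $q>c$ we have $\dim\Ext^q_\Lambda(M,\Lambda)\leq n-1$ by Lemma \ref{lem:ineq}(ii), and only finitely many of these modules are non-zero. By induction there is a dense open set $U\subseteq\PP^m$ such that
\begin{equation}\label{eq:start}
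\varepsilon_{s,c}(M)\leq\delta\quad\text{for all }s\in U.
\end{equation}
It suffices to show that the set $Z=\{s\in U:\varphi_s(M)>\delta\}$ lies on a hypersurface. Suppose that no non-zero form of degree $j-1$ vanishes on $Z$, where $j\geq1$. We will bound $j$ from above. Choose $\Sigma\subseteq Z$ by Lemma \ref{lem:interpolate}, and write $I=I_\Sigma$.

\medskip
\emph{Step 1: successive intersections.} Put $N_0=M$. For $0\leq i\leq m-1$ define recursively
\[
T_i=\Gamma_I(N_i),\qquad M_i=N_i/T_i,\qquad N_{i+1}=M_i/f_iM_i.
\]
Here $f_i\in I$ is a form of degree $j$ that acts injectively on $M_i$, which exists by Lemma \ref{lem:regular}. By Lemma \ref{lem:mult} and induction on $i$,
\begin{equation}\label{eq:bezout}
\dim N_i\leq n-i\qquad\text{and}\qquad e_{n-i}(N_i)\leq j^ie\qquad\text{for }0\leq i\leq m.
\end{equation}

We now separate the contributions of the points of $\Sigma$ to $T_i$. Put $\overline{N}_i=N_i/\Gamma_\fn(N_i)$, and for $s\in\Sigma$ let
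\[
T_{i,s}=\Gamma_{\fp_s}(\overline{N}_i).
\]
Write $J_s$ for the intersection of the ideals $\fp_{s'}$ with $s'\in\Sigma\setminus\{s\}$, taking $J_s=S$ if there are none. An element that lies both in $T_{i,s}$ and in the sum of the other $T_{i,s'}$ is annihilated by powers of $\fp_s$ and of $J_s$. It is therefore annihilated by a power of $\fn$, and so is zero. Thus $\bigoplus_{s\in\Sigma}T_{i,s}$ is a submodule of $\overline{N}_i$.

Let us say that $s\in\Sigma$ is \emph{detected at stage $i$} if $\dim T_{i,s}=n-i$. By Lemma \ref{lem:mult}(ii) and \eqref{eq:bezout}, at most $\kappa j^ie$ points are detected at stage $i$. The number of points detected at one of the stages $0,\ldots,m-1$ is therefore at most $m\kappa e\,j^{m-1}$.

\medskip
\emph{Step 2: every point of $\Sigma$ is detected.} Suppose that $s\in\Sigma$ is not detected at any of these stages. We claim that
\begin{equation}\label{eq:claim}
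\varepsilon_{s,c+i}(N_i)\leq\delta\qquad\text{and}\qquad\varphi_s(T_i)\leq\delta\qquad\text{for }0\leq i\leq m-1.
\end{equation}
The first inequality holds for $i=0$ by \eqref{eq:start}. Assume that it holds for some $i\leq m-1$.

The module $\Gamma_\fn(N_i)$ has zero fibre at $s$ by Lemma \ref{lem:fibre}(ii), so Proposition \ref{prop:defect}(ii) gives $\varepsilon_{s,c+i}(\overline{N}_i)\leq\delta$. Since $s$ is not detected at stage $i$, we have
\[
\dim T_{i,s}<n-i=D-(c+i).
\]
Proposition \ref{prop:defect}(i) therefore shows that $\varphi_s(T_{i,s})\leq\delta$.

The module $T_i$ has a filtration with three factors: $\Gamma_\fn(N_i)$, then $T_{i,s}$, and then a module annihilated by a power of $J_s$. (For the last of these, use $\fp_sJ_s\subseteq I$.) As $J_s\not\subseteq\fm_s$, the first and third factors have zero fibre at $s$. Hence $\varphi_s(T_i)\leq\delta$. Parts (ii) and (iii) of Proposition \ref{prop:defect} now give
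\[
\varepsilon_{s,c+i+1}(N_{i+1})\leq\varepsilon_{s,c+i}(M_i)\leq\delta.
\]
This proves \eqref{eq:claim} by induction on $i$.

The form $f_i$ lies in $\fm_s$, so $M_i$ and $N_{i+1}$ have the same fibre at $s$. By \eqref{eq:claim} and Lemma \ref{lem:fibre}(i) we obtain $\varphi_s(N_i)\leq\max\{\delta,\varphi_s(N_{i+1})\}$ for each $i\leq m-1$. On the other hand, Lemma \ref{lem:fibre}(iv) and \eqref{eq:bezout} give
\[
\varphi_s(N_m)\leq n-m-1=\delta.
\]
Thus $\varphi_s(M)\leq\delta$, contradicting the fact that $s\in Z$.

\medskip
\emph{Step 3: conclusion.} The two previous steps show that
\[
\frac{j^m}{m!}\leq\binom{j+m-1}{m}=|\Sigma|\leq m\kappa e\,j^{m-1},
\]
whence $j\leq m\cdot m!\,\kappa e$. For any larger $j$, some non-zero form of degree $j-1$ must vanish on $Z$. This completes the proof.
\end{proof}

\section{The strongly noetherian property}\label{sec:strong}
We now prove our main results. Generic flatness is obtained in \S\ref{subsec:flat}, first over polynomial rings and then in general. Arbitrary noetherian base rings are handled in \S\ref{subsec:base}.

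\subsection{Generic flatness}\label{subsec:flat}

\begin{prop}\label{prop:flatpoly}
Let $P=k[x_1,\ldots,x_m]$ and let $N$ be a f.g.\ graded $A\otimes P$-module. Then there is a non-zero $g\in P$ such that $N_g$ is flat over $P_g$.
\end{prop}
\begin{proof}
We use the notation of \S\ref{sec:fibres} and identify $P$ with $S/(y_0-1)$. The ring $A\otimes P$ is noetherian, so $N$ has a finite graded presentation. In the presentation matrix, replace $x_i$ by $y_i/y_0$ and multiply every entry by the same large power of $y_0$. The cokernel is a f.g.\ bigraded $\Lambda$-module $M$ with $M/(y_0-1)M\cong N$. The element $y_0-1$ acts injectively on $M$, as one sees by looking at components of lowest $y$-degree. Therefore
\begin{equation}\label{eq:dehom}
M_s\cong N\Lotimes_Pk_s\quad\text{for all }s\in\PP^m\text{ with }y_0(s)\neq0.
\end{equation}

Put $E^q=\Ext^q_\Lambda(M,\Lambda)$. By Lemma \ref{lem:ineq}(ii) we have $\dim E^q\leq(d-q)+m+1$. Theorem \ref{thm:semicont} provides a dense open set $U\subseteq\PP^m$ such that $\varphi_s(E^q)\leq d-q$ for all $q$ and all $s\in U$.

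Fix $s\in U$ and let $Y=(M^\vee)_s$. The module $H^r(Y)$ has a finite filtration by subquotients of the modules $\Tor_i^S(E^{r+i},k_s)$ for $i\geq0$. By Lemma \ref{lem:fibre}(iii) it follows that $\dim H^r(Y)\leq d-r$. Applying Lemma \ref{lem:ineq}(i) to $A$, we find that
\[
\Ext^p_A(H^r(Y),A)=0\quad\text{whenever }p<r.
\]
By \eqref{eq:basechange} we have $M_s\cong\RHom_A(Y,A)$, and $\Ext^p_A(H^r(Y),A)$ contributes to its cohomology in degree $p-r$. Thus $M_s$ has no cohomology in negative degrees.

In view of \eqref{eq:dehom}, this shows that $\Tor^P_1(N,k_s)=0$ for all $s\in U$ with $y_0(s)\neq0$. Each graded component of $N$ is a f.g.\ $P$-module, and so is free at every such point. Any non-zero $g$ that vanishes on the complement of $U$ in $\Spec P$ has the required property.
\end{proof}

\begin{thm}\label{thm:flat}
Assume Hypotheses \ref{hyp:main}, and let $R$ be a commutative $k$-algebra which is a domain. For every finitely presented graded $A\otimes R$-module $N$ there is a non-zero $h\in R$ such that $N_h$ is flat over $R_h$.
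\end{thm}
\begin{proof}
A presentation of $N$ is defined over a f.g.\ subalgebra of $R$, and flatness is preserved by base change. We may therefore assume that $R$ is f.g.\ as a $k$-algebra. By Noether normalisation, $R$ is a finite module over a polynomial subalgebra $P=k[x_1,\ldots,x_m]$. Then $N$ is f.g.\ over $A\otimes P$, so $N_g$ is flat over $P_g$ for some non-zero $g\in P$ by Proposition \ref{prop:flatpoly}. Choose a non-zero $h\in gR$ such that $R_h$ is regular.

Let $\fq$ be a maximal ideal of $R$ that does not contain $h$, and let $L$ be the localisation at $\fq$ of a graded component of $N$. Then $L$ is a f.g.\ module over the regular local ring $R_\fq$, which has dimension $m$. It is also flat over $P$. The maximal ideal $\fq\cap P$ is generated by a regular sequence of length $m$, so $L$ is either zero or of depth $m$. By the Auslander--Buchsbaum formula $L$ is free. Hence $N_h$ is flat over $R_h$.
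\end{proof}

\subsection{Extending the base ring}\label{subsec:base}
An $\N$-graded ring is right noetherian as soon as its graded right ideals are f.g.\ (see \cite{NvO}), so we need only consider graded ideals. The case of a field is due to de Jong and does not use regularity. We recall the argument.

\begin{lemma}[{de Jong, see \cite[\S 5]{ASZ}}]\label{lem:field}
For every field extension $K$ of $k$, the algebra $A\otimes K$ is right noetherian.
\end{lemma}
\begin{proof}
Suppose that $I^1\subsetneq I^2\subsetneq\cdots$ are graded right ideals of $A\otimes K$. For $r\geq1$, consider the collections of subspaces $J^i_a\subseteq A_a$, indexed by $1\leq i\leq r$ and $0\leq a\leq r$, which satisfy
\[
\dim_kJ^i_a=\dim_KI^i_a,\qquad J^i_a\subseteq J^{i+1}_a,\qquad J^i_aA_b\subseteq J^i_{a+b}
\]
whenever these make sense. They are the $k$-points of a closed subscheme $F_r$ of a product of Grassmannians. This scheme has a $K$-point, so it is non-empty.

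The images of the forgetful maps $F_{r'}\to F_r$ are non-empty and closed, and they decrease with $r'$. They therefore stabilise at a closed subset $F_r^\infty$, and the maps $F^\infty_{r+1}\to F^\infty_r$ are surjective on $k$-points. A compatible sequence of $k$-points gives a chain of graded right ideals $J^1\subseteq J^2\subseteq\cdots$ of $A$ in which $J^i$ has the same Hilbert series as $I^i$. This chain is strictly increasing, which is impossible.
\end{proof}

\begin{lemma}\label{lem:torsion}
Let $R$ be a commutative noetherian $k$-algebra, and let $h\in R$ be such that $A\otimes(R/hR)$ is right noetherian. If $N$ is a f.g.\ graded $A\otimes R$-module, then its $h$-power torsion submodule $T$ is noetherian.
\end{lemma}
\begin{proof}
Let $T_i$ be the submodule of $N$ annihilated by $h^i$. The images of the $T_i$ in the noetherian module $N/hN$ stabilise, so $T\subseteq T_i+hN$ for some $i$. Since $T\cap hN=hT$, it follows that $T/T_i=h(T/T_i)$. Each graded component of $T/T_i$ is a f.g.\ $R$-module consisting of $h$-power torsion, and so is annihilated by a power of $h$. Hence $T=T_i$.

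If $h^ix\in T$ then $x\in T$, and so $h^ix=0$. Thus $T$ embeds in $N/h^iN$. The latter has a finite filtration by factors of $N/hN$, and is therefore noetherian.
\end{proof}

We can now prove Theorem \ref{thm:main}.

\begin{thm}\label{thm:strong}
Assume Hypotheses \ref{hyp:main}. Then $A$ is strongly noetherian.
\end{thm}
\begin{proof}
By symmetry it is enough to show that $A\otimes R$ is right noetherian for every commutative noetherian $k$-algebra $R$. Suppose that this fails for some $R$. By noetherian induction we may assume that $A\otimes(R/J)$ is right noetherian for every non-zero ideal $J$ of $R$.

Then $R$ is a domain. Indeed, suppose that $J_1J_2=0$ for non-zero ideals $J_1$ and $J_2$. Then $A\otimes J_1$ is a f.g.\ module over $A\otimes(R/J_2)$. Both it and $A\otimes(R/J_1)$ are thus noetherian right modules, and hence so is $A\otimes R$.

Let $K$ be the field of fractions of $R$ and let $I$ be a graded right ideal of $A\otimes R$. By Lemma \ref{lem:field} there is a f.g.\ graded right ideal $I_0\subseteq I$ such that $I/I_0$ is a torsion $R$-module. Apply Theorem \ref{thm:flat} to $N=(A\otimes R)/I_0$. We obtain a non-zero $h\in R$ such that $N_h$ is flat, and in particular torsionfree, over $R_h$. Hence $I/I_0$ is contained in the $h$-power torsion submodule of $N$, which is noetherian by Lemma \ref{lem:torsion}. It follows that $I$ is f.g. Thus $A\otimes R$ is right noetherian, a contradiction.
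\end{proof}

\section{Modules over regular algebras}\label{sec:modules}
In this final section we draw the geometric consequences of Theorem \ref{thm:strong}. Hypotheses \ref{hyp:main} remain in force.

\subsection{Families and parameter spaces}\label{subsec:param}

\begin{cor}\label{cor:fibres}
Let $R$ be a commutative noetherian $k$-algebra and let $N$ be a f.g.\ graded $A\otimes R$-module. Then $\Spec R$ is a finite union of locally closed subsets on each of which the Hilbert series of $N\otimes_Rk(\fp)$ is constant. Moreover, $\GKdim(N\otimes_Rk(\fp))$ is an upper semicontinuous function of $\fp$.
\end{cor}
\begin{proof}
The module $N$ is finitely presented by Theorem \ref{thm:strong}. Applying Theorem \ref{thm:flat} to $R/\fp$ shows that the Hilbert series of the fibres is constant on a dense open subset of each irreducible closed subset. The first statement follows by noetherian induction.

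The coefficients of the Hilbert series can only increase under specialisation. The set on which the GK dimension is at least a given integer is therefore constructible and stable under specialisation, and so it is closed.
\end{proof}

For the next result we use \cite[Theorem E4.3]{AZ}. Let $F$ be a f.g.\ graded module over a strongly noetherian c.g.\ algebra, and let $\eta:\Z\to\N$ be a function. Consider the functor that sends a commutative noetherian $k$-algebra $R$ to the set of graded factor modules of $F\otimes R$ whose degree $n$ component is projective of rank $\eta(n)$ for all $n$. The theorem states that this \emph{Hilbert functor} is represented by a projective scheme.

\begin{cor}\label{cor:hilb}
For every f.g.\ graded $A$-module $F$ and every $\eta$, the Hilbert functor is represented by a projective scheme. There is also an integer $r$ such that, whenever $F/L$ has Hilbert function $\eta$, the graded submodule $L$ is generated in degrees at most $r$.
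\end{cor}
\begin{proof}
The first statement follows from Theorem \ref{thm:strong}. For the second, cover the Hilbert scheme by finitely many affine open sets $\Spec R$. On each of them the kernel of the universal quotient of $F\otimes R$ is a f.g.\ $A\otimes R$-module. Since the quotient is flat, the fibres of this kernel are the submodules $L$ in question.
\end{proof}

Taking $F=A$ shows that the point modules, and the linear modules of any given dimension, are parameterised by projective schemes. Taking $F=A^e$ and the Hilbert series $e/(1-t)$ gives a projective scheme whose points are the modules with that Hilbert series that are generated in degree 0, together with a basis of their degree 0 component. These include all of the fat point modules of multiplicity $e$ in the sense of \cite[\S 2.1]{Da}.

\begin{cor}\label{cor:canonical}
Suppose that $A$ is generated in degree 1 and that its point scheme $X$ is non-empty. Then there are an automorphism $\sigma$ of $X$, a $\sigma$-ample invertible sheaf $\mathcal{L}$, and a graded homomorphism $A\to B(X,\mathcal{L},\sigma)$ to the twisted homogeneous coordinate ring which is surjective in high degree.
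\end{cor}
\begin{proof}
This is the conclusion of \cite[Theorem 1.1]{RZ1} for a strongly noetherian c.g.\ algebra generated in degree 1. It applies by Theorem \ref{thm:strong}.
\end{proof}

Theorem \ref{thm:strong} also applies to algebras that are only filtered, and to factor rings which may have infinite global dimension.

\begin{cor}\label{cor:filtered}
Let $U$ be an $\N$-filtered algebra such that $\gr U$ is a factor ring of $A$. Then $U$ is strongly noetherian.
\end{cor}
\begin{proof}
For a commutative noetherian $k$-algebra $R$, the ring $\gr(U\otimes R)=(\gr U)\otimes R$ is a factor of $A\otimes R$. It is therefore noetherian, and hence so is $U\otimes R$.
\end{proof}

\subsection{Remarks on the hypotheses}\label{subsec:remarks}

\begin{rem}\label{rem:sharp}
Finite global dimension alone is not enough for Theorem \ref{thm:main}. Rogalski and Sierra \cite{RS} construct noetherian Koszul domains of global dimension 4 and GK dimension 4 that are not strongly noetherian. Their algebras are not AS-Gorenstein, and so they do not satisfy Hypotheses \ref{hyp:main}.
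\end{rem}

The algebras studied in \cite{Da} have the stronger property of being \emph{universally noetherian}, in which the base ring $R$ is allowed to be noncommutative. Our proof uses the points and hypersurfaces of the base in an essential way, and it does not settle the following.

\begin{que}\label{que:universal}
Is every algebra that satisfies Hypotheses \ref{hyp:main} universally noetherian?
\end{que}

\end{document}
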